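\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\advance\hoffset-20mm \advance\textwidth41mm

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\def\AA{{\mathbb A}}
\def\QQ{{\mathbb Q}}
\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\GG{{\mathbb G}}
\def\cC{{\mathcal C}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\sloppy
\title[Automorphisms of affine toric threefolds]
{A Jung--van der Kulk theorem for \\ affine toric threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

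\begin{abstract}
Let $X$ be a simplicial affine toric threefold which is singular along three
invariant curves, and suppose that the transversal singularities avoid three
explicit series. We prove that the connected component of $\Aut(X)$ is the
amalgamated product of the stabilizers of the three total coordinates.
Consequently it is a semidirect product of the acting torus with a free product
of commutative unipotent groups and a free group.
\end{abstract}
\maketitle

\section*{Introduction}

By the theorem of Jung and van der Kulk, the automorphism group of the affine plane
is an amalgam of two explicit subgroups. This paper establishes a theorem of the
same kind for an infinite family of affine toric threefolds.

Singular toric surfaces were treated by Arzhantsev and Zaidenberg~\cite{AZ}.
For an affine toric variety $X$ of higher dimension one knows the orbits of the
connected component $\Aut(X)^0$~\cite{AB} and the group of components~\cite{Ki}.
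Arzhantsev and Bazhov point out in~\cite{AB} that no description of the group
itself is available beyond surfaces. The known structure theorems for $\AA^3$
\cite{Um}, \cite{Wr}, \cite{La} and for the smooth affine quadric~\cite{BFL}
concern tame subgroups, and wild automorphisms exist on $\AA^3$~\cite{SU} and on
the quadratic cone~\cite{AG}. For the full group $\Aut(\AA^n)$ there are two
conjectures: that it is generated by the stabilizers of the spaces
$\langle 1,x_1,\ldots,x_i\rangle$, and that these stabilizers generate their
amalgam along pairwise intersections; see~\cite[Section~4]{Wr}.

We prove toric counterparts of both statements. Let $X=\AA^3/H$, where $H$ is a
finite diagonal group without reflections. Suppose that $X$ is singular along the
image of each coordinate axis, and that no transversal singularity has type
$\frac1h(1,-1)$, $\frac1h(1,1)$ or $\frac1h(1,2)$. Our main result
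(Theorem~\ref{tmain}) says that $\Aut(X)^0$ is generated by the three subgroups
preserving one of the coordinates $x_i$ up to a scalar, and is their amalgamated
product along pairwise intersections. Modulo the torus, an element of the $i$-th
subgroup is a product of triangular transformations over the field $\KK(x_i)$
whose denominators cancel. Thus the description covers all automorphisms,
including the wild ones. To our knowledge, it is the first such description for a
non-degenerate normal affine toric variety of dimension greater than two.

The theorem does not cover $\AA^3$ itself or non-simplicial cones. Threefolds with
a smooth or Gorenstein transversal type do behave differently
(Remark~\ref{rgor}). The other two series are excluded because our estimates
need it, and we do not know whether this is necessary.

In Section~\ref{sec1} we pass to total coordinates and introduce frames, that is,
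coordinate systems consisting of $H$-semi-invariants. Section~\ref{sec2} collects
facts on plane coordinates and derivations. As in the work of Rentschler and
Makar-Limanov, we use leading forms of locally nilpotent derivations, and, as
in~\cite{SU}, degree estimates for Jacobians. In Section~\ref{sec3} we show that a
homogeneous derivation kills a member of a frame. The central step is made in
Section~\ref{sec4}: coordinates over $\KK(z)$ that are optimal for an invariant of
a $\GG_a$-action can be chosen to form a frame together with $z$
(Proposition~\ref{pframe}). The main theorem is proved in Section~\ref{sec5} by
minimizing a Newton distance, in the manner of Varchenko's adapted
coordinates~\cite{Va}, on a complex similar to those of~\cite{Wr}, \cite{La}.
Section~\ref{sec6} contains the free product decomposition (Theorem~\ref{tfree}),
the classification of $\GG_a$-actions on $X$, and an example.

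\section{Simplicial toric threefolds}
\label{sec1}

The ground field $\KK$ is algebraically closed of characteristic zero. Put
$A=\KK[x_1,x_2,x_3]$ and $\omega=dx_1\wedge dx_2\wedge dx_3$, and let $T$ be the
diagonal torus. A non-degenerate simplicial affine toric threefold has the form
$X=\AA^3/H$, where $H\subset T$ is a finite subgroup without reflections.
Its Cox ring is $A$, and $\Cl(X)$ is the character group of $H$.
Unless another group is named, \emph{semi-invariant} refers to $H$.

Let $\chi_i$ be the character of $x_i$, written additively, and let
$H_i=\Ker\chi_i$. Throughout, $\{i,j,k\}=\{1,2,3\}$ when these letters index
coordinates. The characters $\chi_j$ and $\chi_k$ are faithful on $H_i$, so $H_i$ is
cyclic. The transversal singularity of $X$ along the image of the $i$-th axis
is $\AA^2/H_i$.

\begin{definition}
The threefold $X$ is \emph{admissible} if, for all $i,j,k$, the restriction of
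$\chi_j$ to $H_i$ differs from the restrictions of $-\chi_k$, $\chi_k$ and $2\chi_k$.
\end{definition}

This is the condition stated in the introduction. \emph{We assume from now on that
$X$ is admissible.} In particular, the $\chi_i$ are non-zero and pairwise distinct.

\begin{lemma} \label{lchar}
The order of $H_i$ is at least $7$. If $x_j$ and the Laurent monomial
$x_k^{e}x_i^{n}$ have the same character, then $e,n\notin\{-1,0,1,2\}$.
\end{lemma}

\begin{proof}
Modulo $h\le 6$, every unit $e$ satisfies $e=\pm1$, $e=2$ or $2e=1$. For the second
claim, restrict to $H_i$ and to $H_k$.
\end{proof}

\begin{definition}
A \emph{frame} is a triple of semi-invariants generating $A$. A \emph{variable}
is a member of a frame.
\end{definition}

Looking at linear parts, we see that the members of a frame have characters
$\chi_1,\chi_2,\chi_3$ in some order. Hence any frame may play the role of
$(x_1,x_2,x_3)$. Let $G$ be the centralizer of $H$ in $\Aut(A)$, and let $\Sigma$ be
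the group of permutations of the $x_i$ that normalize $H$. As in~\cite{AB}, the
group $\Aut(X)^0$ consists of the automorphisms joined to the identity by an
algebraic family over a rational curve. The next statement is known;
cf.~\cite{Ki}.

\begin{lemma} \label{llift}
We have $\Aut(X)^0=G/H$ and $\Aut(X)=\Aut(X)^0\rtimes\Sigma$.
\end{lemma}

\begin{proof}
By~\cite[Theorem~5.1]{AG}, $\Aut(X)$ is the normalizer of $H$ in $\Aut(A)$ modulo
$H$. The normalizer fixes the origin and permutes the $\chi_i$, so it equals
$G\rtimes\Sigma$. Since $\Aut(X)^0$ acts trivially on $\Cl(X)$
\cite[Section~2]{AB}, it lies in $G/H$. Conversely, conjugation by homotheties
joins an element of $G$ to its linear part, which belongs to $T$.
\end{proof}

\section{Coordinates and derivations}
\label{sec2}

Let $K$ be a field of characteristic zero. A \emph{coordinate} of $K[f,t]$ is a
member of a generating pair. We abbreviate ``non-zero locally nilpotent
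derivation'' to LND. We need three classical facts; see~\cite{Es} and
\cite[Chapter~4]{Fr}.
\begin{enumerate}
\item[(P1)] The kernel of a $K$-linear LND of $K[f,t]$ is generated by a coordinate.
\item[(P2)] Let $F$ be a polynomial in a coordinate, and suppose that $F$ involves
both $f$ and $t$. After possibly exchanging $f$ and $t$, the Newton polygon of $F$
lies in a triangle with vertices $(0,0)$, $(d,0)$, $(0,de)$, where $d,e\ge1$ are
integers, and the part of $F$ on the hypotenuse is $\lambda(f+\beta t^e)^d$ with
$\lambda,\beta\in K^\times$.
\item[(P3)] In a generating pair that is not of degree one, the highest form of
one member is a scalar multiple of a power of the highest form of the other.
\end{enumerate}

\begin{lemma} \label{lcoord}
\begin{enumerate}
\item
The only semi-invariant coordinates of $\KK[x_j,x_k]$ are the multiples of $x_j$
and of $x_k$.
\item
Let $H_i$ act $K$-linearly on $K[f,t]$ so that $f,t$ have characters
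$\chi_j,\chi_k$, and let $P$ be an $H_i$-semi-invariant coordinate. Then one of the
following holds.
\begin{enumerate}
\item[(a)] Up to a scalar and the exchange of $f$ and $t$, we have $P=f+Q(t)$. The
exponents occurring in $Q$ are at least $3$ and are congruent modulo $|H_i|$.
\item[(b)] $P$ contains pure powers $f^{d_1}$ and $t^{d_2}$ with $d_1,d_2\ge3$ and
$1/d_1+1/d_2\le 4/9$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Only coordinates involving both variables need attention, and for them the
binomial in (P2) is semi-invariant. In (1) this contradicts Lemma~\ref{lchar}.
In (2) it gives $e\ge3$. Since $P$ has a non-zero linear part, $f^d$ has the
character of $f$ or of $t$. So $d=1$, which gives (a), or $d\ge3$, which gives (b).
\end{proof}

The kernel of an LND $D$ of a domain is factorially closed and algebraically closed
in that domain, and has transcendence degree one less. The function
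$\deg_Dg=\max\{n\,;\,D^ng\ne0\}$ extends to a \emph{degree function} on the field
of fractions, that is, to the negative of a valuation. Every LND of $A$ preserves
$\omega$. For all this see~\cite{Fr}.

We shall several times grade a localization of $A$ in such a way that $\omega$ is
homogeneous. The leading forms $\overline F$ of the elements $F\in A$ then span an
algebra $\gr A$, which in all our cases has the same field of fractions as $A$. If
$\partial$ is an LND of $A$, then its highest homogeneous component
$\overline\partial$ is an LND of $\gr A$. It preserves $\omega$ and kills
$\overline F$ for every $F\in\Ker\partial$.

\begin{lemma} \label{ljac}
Let $D$ be an LND of a $\KK$-algebra with field of fractions $\Frac A$, and suppose
that $D$ preserves $\omega$. Let $u$ be an extension of $\deg_D$ to a finite
extension of $\Frac A$. Then for all $g_1,g_2,g_3$ in this extension
$$
u(dg_1\wedge dg_2\wedge dg_3/\omega)\le u(g_1)+u(g_2)+u(g_3)-1 .
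$$
\end{lemma}

\begin{proof}
We have $\Frac A=L(\sigma)$, where $L=\Frac\Ker D$ and $D\sigma=1$. Let
$\zeta_1,\zeta_2$ be a transcendence basis of $L$. By invariance,
$\omega=\lambda\,d\zeta_1\wedge d\zeta_2\wedge d\sigma$ with $\lambda\in L$. The
extension embeds in the field of Puiseux series in $1/\sigma$ over $\overline L$ so
that $u$ becomes the degree in $\sigma$. The operators $\partial/\partial\zeta_1$,
$\partial/\partial\zeta_2$ do not raise this degree, and $\partial/\partial\sigma$
lowers it by at least one.
\end{proof}

The last lemma of this section bounds denominators.

\begin{lemma} \label{lpole}
Let $R\supset\QQ$ be a discrete valuation ring with uniformizer $\pi$, and let
$R'\supset R[y]$ be a discrete valuation ring of $(\Frac R)(y)$ with the same
uniformizer. Suppose that $\pi^Nd/dy$ preserves $R'$, and that the residue of $y$ is
algebraic over $R/\pi$ with minimal polynomial $P$. Let $\pi^{-m}F_0\in R'$, where
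$F_0\in R[y]\setminus\pi R[y]$. Then $m\le Nr$, where $r$ is the multiplicity of $P$
in $F_0\bmod\pi$.
\end{lemma}

\begin{proof}
The reduction of the derivative $F_0^{(r)}$ is not divisible by $P$, so
$F_0^{(r)}$ is a unit of $R'$. On the other hand, $\pi^{Nr-m}F_0^{(r)}\in R'$.
\end{proof}

\section{Homogeneous derivations}
\label{sec3}

Homogeneous LNDs of $A$ are complicated in general, and need not kill any
coordinate; see~\cite{Fr2}, \cite{DR}. Admissibility rules this out.

\begin{proposition} \label{phom}
Grade $A$ by non-negative integer weights $w_1,w_2,w_3$, at most one of which is
zero. Let $\partial$ be a homogeneous semi-invariant LND whose kernel contains no
non-constant element of degree zero. Then $\partial$ kills a homogeneous
semi-invariant of the form $x_i+Q(x_j,x_k)$ with $w_i>0$.
\end{proposition}

\begin{proof}
By Miyanishi's theorem, $B=\Ker\partial$ is a polynomial ring $\KK[p,q]$;
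see~\cite[Chapter~5]{Fr}. We may choose $p,q$ to be homogeneous semi-invariants of
positive degree. By~\cite{Da}, the derivation $g\mapsto dp\wedge dq\wedge dg/\omega$
is an LND with kernel $B$, and it is not divisible by any non-constant polynomial.
We replace $\partial$ by it. Prime elements of $B$ remain prime in $A$, and the
general fibre of $(p,q)\colon\AA^3\to\AA^2$ is an affine line. The grading defines
an action of $\KK^\times$.

\smallskip

\emph{Step 1. The set $\{p=q=0\}$ contains at most one coordinate axis.}
A general fibre $C$ lies on an irreducible homogeneous surface
$\{p^a=\lambda q^b\}$, and this surface contains $\{p=q=0\}$. Remove the fixed
points of $\KK^\times$ and pass to the quotient by $\KK^\times$. The surface maps to
an irreducible curve, and the image of $C\cong\AA^1$ misses at most one point of
this curve. So $\{p=q=0\}$ contains at most one non-trivial $\KK^\times$-orbit. This
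settles the case of positive weights. If $w_i=0$, then $x_i$ is non-constant on $C$.
Hence the image of $C$ is closed, and $\{p=q=0\}$ is just the $i$-th axis.

\smallskip

\emph{Step 2. The action of $H$ on $B$.} This action is faithful. Indeed, an element
acting trivially has a fixed point on every general fibre, so it fixes a surface.

Number the axes so that the first two are not contained in $\{p=q=0\}$, and suppose
that $p\not\equiv0$ on the first. Then $H_1$ fixes $p$ and acts faithfully on $q$,
and so $q$ vanishes on the first axis. The surface $\{p=1\}$ is smooth, and $q$ is an
$\AA^1$-fibration on it. Therefore the fibre $\{p=1,\,q=0\}$ is a disjoint union of
affine lines \cite[Chapter~3, Section~1.4]{Mi}. As $\{q=0\}$ is irreducible, a finite
subgroup of $\KK^\times$ permutes these lines transitively. One of them meets the
first axis. It follows that
\begin{equation} \label{elines}
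H_1 \text{ preserves every component of } \{p=p_0,\ q=0\} \text{ for all } p_0\ne0 .
\end{equation}
If $p\not\equiv0$ on the second axis too, then $H_2$ also preserves these lines. The
commuting groups $H_1$ and $H_2$ then have a common fixed point on each of them,
whereas their only common fixed point is the origin. Hence $q\not\equiv0$ on the
second axis, so $H_2$ fixes $q$ and acts faithfully on $p$.

\smallskip

\emph{Step 3. A divisibility.} Let $c\in B$ be the greatest common divisor of the
non-zero ideal $\partial(A)\cap B$. It is a homogeneous semi-invariant. Let $\pi$ be
a prime factor of $c$ of multiplicity $N$, and choose a semi-invariant $y\in A$ with
$\partial y=\pi^Ng$, where $g\in B\setminus\pi B$. The derivation induced by
$\partial$ on $A/\pi A$ is non-zero and kills $y$. So the residue of $y$ is algebraic
over $\Frac(B/\pi B)$. Its degree is at least two: otherwise $g_1y-g_2=\pi y'$ with
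$g_1\in B\setminus\pi B$, $g_2\in B$, $y'\in A$, and then
$\partial y'=\pi^{N-1}g_1g$.

An element $F\in A$ with $\deg_\partial F=n$ is a polynomial of degree $n$ in $y$
over $\Frac B$. By Lemma~\ref{lpole}, applied to $B_{(\pi)}$ and $A_{(\pi)}$, its
coefficients have poles of order at most $Nn/2$ along $\pi$. Thus $\partial^nF$
vanishes to order at least $Nn/2$, and
\begin{equation} \label{ediv}
c^n \ \text{ divides } \ (\partial^nF)^2 .
\end{equation}

\emph{Step 4. We have $c=p^Nq^M$ with $\min(N,M)\le1$.} Choose
$\sigma\in A\otimes_B\Frac B$ with $\partial\sigma=1$. Then
$A\subset(\Frac B)[\sigma]$ and $\omega=dp\wedge dq\wedge d\sigma$. Grade this ring by
the degree in $\sigma$. Take a partial derivative $D$ of $A$ with $\Ker D\ne B$, and
$F\in\Ker D\setminus B$. Put $u=\deg_{\overline D}$. This function is non-negative on
$B$ and vanishes on $\overline F=\sigma^n\partial^nF/n!$, where $n>0$. By
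\eqref{ediv} we get $u(\sigma)\le-u(c)/2$. Put $\alpha=1+u(c)/2$. By
Lemma~\ref{ljac}, for $g,g'\in B$ we have
\begin{equation} \label{ebase}
u(g_pg'_q-g_qg'_p)\le u(g)+u(g')-\alpha .
\end{equation}
In particular, $u(p)+u(q)\ge\alpha>u(c)/2$. So $p^2q^2$ does not divide $c$.

Suppose that $c$ has a prime factor other than $p$ and $q$. It is a binomial, and
the product of its distinct $H$-translates is a semi-invariant binomial
$c'=p^a-\lambda q^b$ dividing $c$. Step~2 and Lemma~\ref{lchar} give $a,b\ge7$. Apply
\eqref{ebase} to the pairs $(c',q)$ and $(c',p)$. Since $u(c')<2\alpha$, we obtain
$$
6u(p)<\alpha+u(q),\qquad 6u(q)<\alpha+u(p).
$$
This contradicts $u(p)+u(q)\ge\alpha>0$.

\smallskip

\emph{Step 5. Neither $N$ nor $M$ equals one.} By symmetry it suffices to exclude
$M=1$. Choose $y$ as in Step~3, with $\partial y=qg$. The semi-invariant $g\in B$ is
not divisible by $q$, so $H_1$ fixes it. On the surface $\{q=0\}$ the function $y$ is
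non-zero and algebraic over $\KK(p)$. By \eqref{elines}, the group $H_1$ fixes $y$ as
well. Hence it fixes $\omega=dp\wedge dq\wedge dy/(qg)$. This means that
$\chi_2=-\chi_3$ on $H_1$, contrary to admissibility.

\smallskip

We may now assume that $c\in\KK[p]$. Then $\partial$ has a slice after localization,
that is, $A\otimes_{\KK[p]}\KK(p)$ is a polynomial ring in two variables over
$\KK(p)$. A polynomial in three variables with this property is a coordinate of $A$
\cite{Ka}, \cite{DK}. So $p$ has no critical points, and its linear part is a
multiple of some $x_i$. By homogeneity $p=gx_i+Q(x_j,x_k)$, where $g$ has degree zero.
If $g$ is non-constant, then, say, $w_k=0$ and $g\in\KK[x_k]$. As $x_j^3$ divides $Q$
by Lemma~\ref{lchar}, a root of $g$ would give a critical point of $p$. Hence $g$ is
a constant.
\end{proof}

\section{Planes over a rational function field}
\label{sec4}

Fix a variable $z$, and let $H_z$ be the kernel of its character. Put $K=\KK(z)$ and
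$A_K=A\otimes_{\KK[z]}K$, and consider the bracket
$$
\{g,g'\}=dz\wedge dg\wedge dg'/\omega .
$$

\begin{definition}
A \emph{$z$-pair} is a pair of semi-invariants $f,t\in A$ with $A_K=K[f,t]$.
\end{definition}

The bracket of a $z$-pair is a non-zero semi-invariant in $\KK[z]$, and
Lemma~\ref{lcoord}(2) applies to the action of $H_z$ on $K[f,t]$. For $c\in\KK$ we
write $\pi=z-c$, $O=\KK[z]_{(\pi)}$ and $A_O=A\otimes_{\KK[z]}O$.

\begin{lemma} \label{lloc}
Let $f,t\in A_O\setminus\pi A_O$ be $H_z$-semi-invariants with $A_K=K[f,t]$. If
$\ord_c\{f,t\}=0$, then $A_O=O[f,t]$. Otherwise the kernel of $\KK[f,t]\to A/\pi A$
is generated by an $H_z$-semi-invariant coordinate $P$ involving both $f$ and $t$.
In particular, a $z$-pair with constant bracket forms a frame together with $z$.
\end{lemma}

\begin{proof}
The residues of $f$ and $t$ are non-zero and have non-trivial characters, so they
are non-constant. They are algebraically independent exactly when
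$\ord_c\{f,t\}=0$, and then $A_O=O[f,t]$. Otherwise the kernel is generated by an
irreducible $H_z$-semi-invariant $P$ involving both $f$ and $t$. In this case some
member of a frame containing $z$ has the form $\pi^{-m}Y$ with $m>0$ and
$Y\in O[f,t]\setminus\pi O[f,t]$. The reduction of $Y$ is a non-zero multiple of $P$.
Since $Y$ is a coordinate over $K$, the derivation $Y_f\partial_t-Y_t\partial_f$ is
locally nilpotent. Its reduction is an LND of $\KK[f,t]$ which kills the reduction of
$Y$, and hence kills $P$. By (P1), $P$ is a coordinate.
\end{proof}

Call an element of $A$ \emph{primitive} if it is not divisible by any $z-c$. Let
$\cT_z$ be the graph whose edges are the $z$-pairs of primitive elements, and whose
vertices are their members, taken up to constant factors. For a vertex $t$, the
derivation $\{t,\cdot\}$ is an LND of $A$. Its kernel is $A\cap K[t]=\KK[z,t]$,
because $t$ is non-constant modulo each $z-c$.

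\begin{lemma} \label{ltree}
The graph $\cT_z$ is a tree. If $(f,t)$ is an edge and $g$ is a vertex on the side of
$f$, then the highest form of $g\in K[f,t]$ for the total degree is a scalar multiple
of a power of $f$.
\end{lemma}

\begin{proof}
The reduction of degree provided by (P3) takes semi-invariants to semi-invariants, so
$\cT_z$ is connected. Along a path $t=g_{-1},\,f=g_0,\,g_1,\ldots$ without
backtracking we have $g_{n+1}=\lambda_ng_{n-1}+Q_n(g_n)$ with $\deg Q_n\ge3$, by
Lemma~\ref{lcoord}. Thus the degrees increase from $g_0$ on, and the highest forms
are multiples of powers of $f$.
\end{proof}

Now grade $K[f,t]$ by positive coprime weights $\deg f=a$, $\deg t=b$.

\begin{definition}
A homogeneous element of degree $s(a+b)>0$, where $s\in\QQ$, is \emph{semistable} if
all its irreducible factors over $\overline K$ have multiplicity at most $s$.
\end{definition}

The next lemma plays the part that the canonical bundle formula plays in birational
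geometry.

\begin{lemma} \label{lgamma}
Let $\Phi$ be semistable of degree $s(a+b)$. There are a finite extension $K'/K$ and
an element $\gamma\in K^\times\otimes\QQ$ with the following property. If a degree
function $u$ on $K'(f,t)$, trivial on $\KK$, and a number $\alpha$ satisfy
\begin{equation} \label{earea}
u(\{g,g'\})\le u(g)+u(g')-\alpha \quad\text{for all } g,g',
\end{equation}
then $u(\Phi)/s\ge\alpha+u(\gamma)$.
\end{lemma}

\begin{proof}
Over a Galois extension $K'$ we have
$\Phi=\lambda f^{m_0}t^{m_1}\prod_{i\ge2}\xi_i^{m_i}$, where $\xi_i=f^b-c_it^a$ and
the $c_i$ are distinct and non-zero. Put $\xi_0=f^b$, $\xi_1=t^a$,
$\eta=f^{b-1}t^{a-1}$, and
$$
\theta_0=\frac{m_0/s+b-1}{b},\qquad \theta_1=\frac{m_1/s+a-1}{a},\qquad
\theta_i=\frac{m_i}{s}\quad(i\ge2).
$$
Then $\Phi=\lambda\bigl(\eta^{-1}\prod\xi_i^{\theta_i}\bigr)^s$ in
$K'(f,t)^\times\otimes\QQ$. Semistability gives $0\le\theta_i\le1$, and comparison of
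degrees gives $\sum\theta_i=2$. So $(\theta_i)$ is a rational convex combination of
vectors having two entries equal to one and the others zero. In other words,
$$
\Phi=\lambda\prod_{i<j}(\xi_i\xi_j/\eta)^{s\theta_{ij}},\qquad
\theta_{ij}\ge0,\qquad \sum\theta_{ij}=1 .
$$
We have $\{\xi_i,\xi_j\}=c_{ij}\eta$ with $c_{ij}\in K'^\times$. By \eqref{earea},
$u(\xi_i\xi_j/\eta)\ge\alpha+u(c_{ij})$. This proves the inequality with
$\gamma'=\lambda^{1/s}\prod c_{ij}^{\theta_{ij}}$ in place of $\gamma$. It holds for
all Galois conjugates of $u$ as well. Hence we may take for $\gamma$ the geometric
mean of the conjugates of $\gamma'$.
\end{proof}

\begin{proposition} \label{pframe}
Let $F\in A$ be killed by an LND $\partial$. Let $v$ be the degree function on $A_K$
defined by a $z$-pair $(f,t)$ and weights $(a,b)$. Suppose that one of the following
holds.
\begin{enumerate}
\item[(i)] The weights are positive, and the leading form of $F$ is semistable.
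\item[(ii)] The weights are $(1,0)$, the number $n=\deg_fF$ is positive, and the
coefficient of $f^n$ in $F$ has degree at least $n$ in $t$.
\end{enumerate}
Then $v$ is defined, with the same weights, by a $z$-pair that forms a frame together
with $z$.
\end{proposition}

\begin{proof}
The hypotheses depend only on $v$. Among the $z$-pairs defining $v$ with the given
weights, choose $(f,t)$ so that $J=\{f,t\}\in\KK[z]$ has the least degree. By
Lemma~\ref{lloc} we have to show that $J$ is constant. Minimality implies the
following statement, and the one with $f$ and $t$ exchanged:
\begin{equation} \label{emin}
\text{if } Q\in\KK[t] \text{ and } v(Q)\le v(f), \text{ then } z-c
\text{ does not divide } f+Q \text{ in } A .
\end{equation}
Indeed, otherwise some $H$-isotypic component of $(f+Q)/(z-c)$ could replace $f$, and
the degree of $J$ would drop. In particular, $f$ and $t$ are primitive.

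In case (i) let $\Phi=\overline F$, of degree $s(a+b)$. In case (ii) we take leading
forms with respect to weights $(a',1)$, where $a'$ is so large that
$\overline F=\lambda f^nt^{n'}$ with $n'\ge n$, and we put $\Phi=\lambda(ft)^n$ and
$s=n$. In both cases $\Phi$ is semistable. Let $\gamma$ be given by
Lemma~\ref{lgamma}. We estimate $\gamma$ at every place of $K$.

\smallskip

\emph{Step 1. We have $\deg\gamma<1$.} If $\overline\partial z=0$, then
$\overline\partial$ is a $K$-linear LND of $K[f,t]$. By (P1), $\overline F$ is then a
multiple of a power of a homogeneous coordinate. This is impossible in case (ii), and
it contradicts semistability in case (i), since such a coordinate has degree $a$ or
$b$. So $\overline\partial z\ne0$.

Let $u$ extend $\deg_{\overline\partial}$ to $K'(f,t)$, and put $\mu=u(z)>0$. By
Lemma~\ref{ljac}, condition \eqref{earea} holds with $\alpha=1-\mu$. As
$u(\overline F)=0$ and $u(t)\ge0$, we have $u(\Phi)\le0$. Therefore
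$0\ge1-\mu+\mu\deg\gamma$, which proves the claim.

\smallskip

\emph{Step 2. Let $c\in\KK$ and $N=\ord_cJ$. Then $\ord_c\gamma\ge\min(1,N/2)$.}
For a rational $\ell\ge0$, let $u_\ell$ be a degree function on $K'(f,t)$ that extends
$-\ord_c$ and is monomial in $f,t$, with $u_\ell(f)=0$ and $u_\ell(t)=-\ell$. It
satisfies \eqref{earea} with $\alpha=N-\ell$. Hence
\begin{equation} \label{elocal}
\ord_c\gamma\ge N-\ell-u_\ell(\Phi)/s .
\end{equation}
If $N=0$, then $F\in O[f,t]$, and we take $\ell=0$.

Let $N>0$, and let $P$ be the coordinate from Lemma~\ref{lloc}. Write
$F=\pi^{-m}F_0$ with $F_0\in O[f,t]\setminus\pi O[f,t]$, and let $r$ be the
multiplicity of $P$ in $F_0\bmod\pi$. Lemma~\ref{lpole}, with $R=\KK[z,t]_{(\pi)}$ and
$R'=A_{(\pi)}$, gives $u_0(\Phi)\le m\le Nr$. So $\ord_c\gamma\ge N(1-r/s)$. In case
(ii), \eqref{emin} and Lemma~\ref{lcoord} imply $\deg_fP\ge3$, whence $r\le s/3$. In
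case (i) we have $r\le s(a+b)/v(P)$, and this is at most $4s/9$ if $P$ is of type (b)
in Lemma~\ref{lcoord}. The claim follows in these situations.

It remains to treat case (i) with $P$ of type (a). Exchanging $f$ and $t$ if
necessary, we have $P=f+Q_0(t)$ with $d=\deg Q_0\ge3$. Rescale $v$ so that $v(t)=1$ and
$v(f)=\kappa$. Then $v(F)=s(\kappa+1)$, and $\kappa<d$ by \eqref{emin}. Consider all
polynomials $Q\in O[t]$ of degree $d$ which have invertible leading coefficient and
the same $H_z$-character as $f$. Choose $Q$ and $N_1$ so that
$$
y=\pi^{-N_1}(f+Q(t))\in A_O
$$
and $N_1$ is maximal. Then $N_1\ge1$, and $N_2:=\ord_c\{y,t\}=N-N_1\ge0$.

The monomials $t^if^jy^l$ with $i<d$ form an $O$-basis of $O[y,t]$. Up to units, their
leading forms are $t^if^j(t^d/\pi^{N_1})^l$. These are linearly independent over $K$,
and $u_\ell\le0$ on each of them for $\ell=N_1/d$. Now write $F=\pi^{-m_1}F_1$ with
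$F_1\in O[y,t]\setminus\pi O[y,t]$. It follows that $u_\ell(\Phi)\le m_1$, and that
every basis monomial occurring in $F_1$ satisfies $i+j\kappa+ld\le s(\kappa+1)$. We
claim that
\begin{equation} \label{em}
m_1\le N_2\,s\,(1-1/d).
\end{equation}

If $N_2=0$, this is clear, as $A_O=O[y,t]$. Otherwise let $P_1\in\KK[y,t]$ be the
coordinate attached to $(y,t)$ by Lemma~\ref{lloc}. Let $\nu$ be the weighted degree on
$\KK[y,t]$ with $\nu(y)=d$ and $\nu(t)=\kappa/d<1$. Since $f\equiv-Q(t)$ modulo
$\pi O[y,t]$, we get $\nu(F_1\bmod\pi)\le s(\kappa+1)$. By Lemma~\ref{lpole},
$$
m_1\le N_2\,s\,(\kappa+1)/\nu(P_1).
$$
If $\deg_yP_1\ge3$, then $(\kappa+1)/\nu(P_1)\le(d+1)/(3d)\le1-1/d$. If not, then
$P_1=y+Q_1(t)$ by Lemma~\ref{lcoord}. The maximality of $N_1$ forces $\deg Q_1>d$, for
otherwise $Q+\pi^{N_1}Q_1$ would be a better choice than $Q$. Since $\deg Q_1\equiv d$
modulo $|H_z|$, we have $\deg Q_1\ge d+7$. Thus $\nu(P_1)\ge\max(d,\kappa(d+7)/d)$, and
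$$
\frac{\kappa+1}{\nu(P_1)}\le\frac{d}{d+7}+\frac1d\le1-\frac1d ,
$$
because $d\ge3$. This proves \eqref{em}. Now \eqref{elocal} yields
$$
\ord_c\gamma\ge N_1(1-1/d)+N_2/d .
$$
The right-hand side is at least $1/2$, and it is at least $1$ when $N\ge2$.

\smallskip

\emph{Step 3.} Since $\sum_c\ord_c\gamma=\deg\gamma<1$, the polynomial $J$ has degree
at most one. It is semi-invariant, so it is either a constant or a multiple of $z$.
Suppose the latter, and take $c=0$. The coordinate $P$ is now $H$-semi-invariant, and
we may assume that its linear part is $f$. As $P$ is irreducible and involves $t$, it
contains a pure power $t^e$. The element $y=P(f,t)/z$ lies in $A$, and the Jacobian of
$(z,y,t)$ does not vanish at the origin. Hence $z,y,t$ have the characters
$\chi_1,\chi_2,\chi_3$ in some order. But $y$ has the character of $t^ez^{-1}$, which
contradicts Lemma~\ref{lchar}.
\end{proof}

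\section{The amalgam structure}
\label{sec5}

Let $G_i\subset G$ be the stabilizer of the line $\KK x_i$. Let $U_i$ be the group of
automorphisms $x_i\mapsto x_i+Q(x_j,x_k)$ fixing $x_j$ and $x_k$, where $Q$ is a
semi-invariant of character $\chi_i$. It is generated by the root subgroups attached
to the $i$-th ray of the cone of $X$. We have $G_j\cap G_k=T\ltimes U_i$.

\begin{theorem} \label{tmain}
Let $X=\AA^3/H$ be an admissible toric threefold. Then $G$ is the amalgamated product
of $G_1$, $G_2$, $G_3$ along their pairwise intersections. Consequently, $\Aut(X)^0$ is
the amalgamated product of $G_1/H$, $G_2/H$, $G_3/H$ along their pairwise
intersections.
\end{theorem}

Let $\cC$ be the two-dimensional simplicial complex whose vertices are the variables
up to scalars, and whose triangles are the frames. We shall prove that $\cC$ is
connected and simply connected. Let $\cC_0$ be the component containing
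$(x_1,x_2,x_3)$.

The \emph{distance} of a non-zero polynomial, in given coordinates, is the minimum of
its weighted degree over all non-negative weights with sum one. The minimum is
attained at rational weights. By linear programming duality, the distance is the
largest $s$ such that the Newton polytope contains a point all of whose entries are at
least $s$.

For a fixed number $n$ of coordinates there is no infinite decreasing sequence of
distances. Indeed, a point realizing the distance lies in the convex hull of $n+1$
exponents. By Dickson's lemma, in an infinite sequence of such $(n+1)$-tuples some
tuple is dominated by a later one.

\begin{proposition} \label{pdesc}
Let $\partial$ be a semi-invariant LND of $A$, and let $F\in\Ker\partial$ be a
semi-invariant. Then $F\in\KK[z,t]$ for some vertex $z$ of $\cC_0$ and some vertex $t$
of $\cT_z$.
\end{proposition}

\begin{proof}
Assume the contrary. Then $F$ has positive distance in every frame of $\cC_0$, and
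also, as an element of $\KK(z)[f,t]$, in every $z$-pair with $z\in\cC_0$. Let $s$ be
its least distance in a frame of $\cC_0$.

\smallskip

\emph{Step 1. In any $z$-pair with $z\in\cC_0$, the distance of $F$ is at least $s$. If
the value $s$ is attained at positive weights, then the corresponding leading form is
semistable.}

Fix $z$, and choose a $z$-pair and rational weights giving the least value $s'$.
Suppose first that the weights are positive and proportional to coprime $(a,b)$. Assume
that $\overline F$ has an irreducible factor $\xi$ over $\overline K$ of multiplicity
greater than $s'$. Then $\deg\xi<a+b$, so $\xi$ is $f$, $t$, or a binomial linear in
one of them. Such a factor is unique, since the degrees of two non-proportional
irreducible forms add up to at least $a+b$. So we may take $\xi$ to be a semi-invariant
in $A$. After a homogeneous change of the pair, and a possible exchange of its members,
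$\xi=f$. Every monomial $f^it^j$ of $\overline F$ then has $i>s'>j$. Transferring a
little weight from $f$ to $t$ lowers the degree of $F$, a contradiction. Thus condition
(i) of Proposition~\ref{pframe} holds.

If the weights are $(1,0)$, then condition (ii) holds by the dual description of the
distance. In either case the degree function comes from a frame containing $z$, with
weight zero on $z$. Hence $s'\ge s$, and both assertions follow.

\smallskip

\emph{Step 2.} Take a frame of $\cC_0$ and rational weights $w$ at which the value $s$
is attained. We denote this frame by $(x_1,x_2,x_3)$ again, and take leading forms with
respect to $w$. The Newton polytope of $F$ contains a point $m$ whose entries are all at
least $s$. Since $\langle w,m\rangle\le s$, we see that
\begin{equation} \label{epoint}
m \text{ lies in the Newton polytope of } \overline F,\qquad m_i\ge s,\qquad
m_i=s \ \text{ if } w_i>0 .
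\end{equation}
In particular, $\overline F$ involves all three variables. By the minimality of $s$,
such a point also exists after any homogeneous change of the frame of the form
$x_i\mapsto x_i+Q(x_j,x_k)$.

Suppose that $w=(1,0,0)$. Then $x_1$ divides $\overline F$, so
$\overline\partial x_1=0$. Thus $\overline\partial$ is a power of $x_1$ times a
semi-invariant LND of $\KK[x_2,x_3]$. By (P1) and Lemma~\ref{lcoord}(1), its kernel is
$\KK[x_1,x_2]$ or $\KK[x_1,x_3]$. This is impossible, so at most one weight is zero.

If $w_i=0$, then $\overline F$ is semistable over $\KK(x_i)$ by Step~1. As in the proof
of Proposition~\ref{pframe}, this implies $\overline\partial x_i\ne0$. Therefore
Proposition~\ref{phom} applies to $\overline\partial$ in all cases. After a homogeneous
change of the frame and renumbering, we have $\overline\partial x_1=0$ and $w_1>0$.

\smallskip

\emph{Step 3.} By (P1), $\overline F$ is a polynomial in a coordinate of
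$\KK(x_1)[x_2,x_3]$. Its coefficients are monomials in $x_1$, by homogeneity. By (P2),
after possibly exchanging $x_2$ and $x_3$, its part on the hypotenuse is
$$
\lambda x_1^{l}\,(x_2+\beta x_1^{-N}x_3^e)^d,\qquad \lambda,\beta\in\KK^\times,\quad
N\in\ZZ,\quad l\ge Nd .
$$
If $N\le0$, we replace $x_2$ by the binomial in parentheses. This is a homogeneous
change of the frame, and it lowers $\deg_{x_2}\overline F+\deg_{x_3}\overline F$. After
finitely many such changes we have $N>0$. Then $N\ge2$ by Lemma~\ref{lchar}.

On the plane $\langle w,\mu\rangle=s$, the entry $\mu_1$ is an affine function of
$(\mu_2,\mu_3)$ which does not increase with $\mu_3$. Over the hypotenuse it equals
$l-N(d-\mu_2)\ge N\mu_2$. Hence $m_1\ge Nm_2\ge2s$, which contradicts \eqref{epoint}.
\end{proof}

The link of a vertex $z$ in $\cC$ is a subgraph of the tree $\cT_z$.

\begin{proposition} \label{psep}
If two neighbours of a vertex $z$ of $\cC$ are joined by an edge path avoiding $z$,
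then they are joined in the link of $z$.
\end{proposition}

\begin{proof}
Let $(f,t)$ be an edge of $\cT_z$ such that $(z,f,t)$ is not a frame. It suffices to
show that the two neighbours lie on the same side of it. Use the total degree on
$K[f,t]$, and for non-zero $g\in A$ put
$$
\varepsilon(g)=2\cdot(\text{multiplicity of } f \text{ in } \overline g)-\deg g .
$$
Then $\varepsilon(gg')=\varepsilon(g)+\varepsilon(g')$. If $g\notin\KK[z]$ and
$\varepsilon(g)=0$, then $\overline g$ is semistable.

Let $y,y'$ be adjacent vertices of $\cC$ different from $z$, and let $F=y^iy'^j$ with
$i,j\ge0$ not both zero. This polynomial is killed by an LND and does not lie in
$\KK[z]$. Every $z$-pair defining the total degree consists of $K$-multiples of $f$ and
$t$, so none of these pairs forms a frame with $z$. By Proposition~\ref{pframe}, we get
$i\varepsilon(y)+j\varepsilon(y')\ne0$. Hence $\varepsilon(y)$ and $\varepsilon(y')$
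are non-zero and have the same sign.

Thus the sign of $\varepsilon$ is constant along a path avoiding $z$. By
Lemma~\ref{ltree}, it is positive on the vertices of $\cT_z$ on the side of $f$, and
negative on the side of $t$.
\end{proof}

\begin{lemma} \label{lforest}
The incidence graph of the edges and the triangles of $\cC$ is a forest.
\end{lemma}

\begin{proof}
A path without backtracking corresponds to a sequence of frames, each obtained from the
preceding one by a change $y_i\mapsto y_i+Q(y_j,y_k)$ with $Q\ne0$, where consecutive
changes have different indices $i$. Take the first frame as the coordinate system, and
use the graded lexicographic order. We claim that after each change the leading
exponents $e_1,e_2,e_3$ are pairwise linearly independent, and that the one just
changed has degree greater than all earlier ones.

Indeed, $e_j$ and $e_k$ are independent, so the leading terms of the monomials of $Q$
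do not cancel. By Lemma~\ref{lchar}, the leading exponent of $Q(y_j,y_k)$ is
$ae_j+be_k$ with $a,b\ge3$. One of $e_j,e_k$ has the largest degree among the three.
So $ae_j+be_k$ is the new leading exponent, and the claim follows. In particular, the
path is not closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tmain}]
Let $(y_1,y_2,y_3)$ be a frame. Proposition~\ref{pdesc} gives $y_1y_2\in\KK[z,t]$ with
$z\in\cC_0$. Both $\KK[z,t]$ and $\KK[y_1,y_2]$ are kernels of LNDs, and the first
contains $y_1$ and $y_2$, so they coincide. By Lemma~\ref{lcoord}(1), $z$ is a multiple
of $y_1$ or $y_2$. Hence $\cC$ is connected.

Regard the forest of Lemma~\ref{lforest} as a subgraph of the barycentric subdivision
of $\cC$. Consider a simple closed edge path in $\cC$. By Proposition~\ref{psep}, at
each of its vertices $z$ the preceding and the following vertex are joined in the link
of $z$. So, within the star of $z$, the part of the path between the midpoints of the
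two edges at $z$ can be pushed into the forest. The whole path is therefore
null-homotopic, and $\cC$ is simply connected.

The group $G$ acts transitively on the triangles and preserves the characters of the
vertices. So the triangle $(x_1,x_2,x_3)$ is a strict fundamental domain. A group
acting on a simply connected complex with such a fundamental domain is the direct limit
of the stabilizers of its faces \cite[Chapter~II.12]{BH}. This is the assertion for
$G$. The assertion for $\Aut(X)^0$ follows from Lemma~\ref{llift}, since $H$ is central
and lies in every $G_i$.
\end{proof}

\section{Free product decomposition}
\label{sec6}

We now make the vertex groups explicit. Let $G^u\subset G$ consist of the automorphisms
with trivial linear part, and put $G_i^u=G_i\cap G^u$. Then $G=T\ltimes G^u$ and
$G_i=T\ltimes G_i^u$.

Fix $z=x_i$. Let $\widetilde U_j$ be the group of automorphisms
$x_j\mapsto x_j+Q(x_k)$ of $A_K$, where $Q\in\KK(z)[x_k]$ is a semi-invariant of
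character $\chi_j$, and define $\widetilde U_k$ in the same way. For a vertex $t$ of
$\cT_z$, let $U(z,t)$ be the commutative group of all $\exp(g\{t,\cdot\})$ such that
$g\in\KK[z,t]$ and the derivation $g\{t,\cdot\}$ commutes with $H$. For instance,
$U(x_i,x_k)=U_j$.

\begin{theorem} \label{tfree}
Let $X$ be an admissible toric threefold.
\begin{enumerate}
\item
The group $G_i^u$ consists of those elements of the free product
$\widetilde U_j*\widetilde U_k$ that send $x_j$ and $x_k$ to polynomials.
\item
We have
$$
\Aut(X)^0\cong(T/H)\ltimes(U_1*U_2*U_3*W_1*W_2*W_3).
$$
Here $W_i$ is the free product of the free group $\pi_1(\cT_{x_i}/G_i^u)$ and the groups
$U(x_i,t)$, where $t$ runs through suitable representatives of the $G_i^u$-orbits of
vertices of $\cT_{x_i}$ other than the orbits of $x_j$ and $x_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) The group $\widetilde U_j$ acts simply transitively on the edges of $\cT_z$ at the
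vertex $x_k$, and similarly for $\widetilde U_k$. By Lemma~\ref{ltree}, these two groups
generate their free product, which is transitive on the edges. So every
$\phi\in G_i^u$ is the product of an element of $\widetilde U_j*\widetilde U_k$ and a
diagonal transformation over $K$. The latter is the part of $\phi$ linear in $x_j,x_k$.
Its entries are units of $\KK[z]$, so they equal one. Conversely, an element of
$\widetilde U_j*\widetilde U_k$ with polynomial components has Jacobian one, and it is
an automorphism of $A$ by Lemma~\ref{lloc}.

(2) The group $G_i^u$ acts on $\cT_z$ without inversions, since the ends of an edge have
different characters. An element preserving a vertex $t$ multiplies $t$ by a constant.
This constant is one, because the lowest form of $t$ is preserved. Hence the stabilizers
of the edges are trivial.

If $(f,t)$ is an edge, then an element of the stabilizer of $t$ has Jacobian one, so it
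has the form $f\mapsto f+Q(t)$. Its logarithm is a derivation $g\{t,\cdot\}$ of $A$ with
$g\in K[t]$. As $t$ is non-constant modulo each $z-c$, we get $g\in\KK[z,t]$. So the
stabilizer is $U(z,t)$.

Choose a maximal subtree of $\cT_z/G_i^u$ containing the image of the edge $(x_j,x_k)$.
Bass--Serre theory \cite[Chapter~I, \S5]{Se} gives $G_i^u=U_j*U_k*W_i$. Finally, $G^u$
acts on $\cC$ with the same fundamental domain as $G$. The stabilizer of the triangle
is trivial, and the stabilizers of its edges and vertices are the groups $U_i$ and
$G_i^u$. Their direct limit is the required free product.
\end{proof}

We also obtain an analogue of Rentschler's theorem (P1).

\begin{corollary} \label{cact}
Every $\GG_a$-action on an admissible toric threefold is induced by a derivation
$F\mapsto g\,dz\wedge dt\wedge dF/\omega$, where $z$ is a variable, $t$ is a vertex of
$\cT_z$, and $g\in\KK[z,t]$.
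\end{corollary}

\begin{proof}
A non-trivial action lifts to an LND $\partial$ of the Cox ring commuting with $H$;
see~\cite[Section~4.2]{ADHL}. Apply Proposition~\ref{pdesc} to the product of two
algebraically independent semi-invariants in $\Ker\partial$. We get
$\Ker\partial=\KK[z,t]$. Hence $\partial=g\{t,\cdot\}$ with $g\in K[t]$, and
$g\in\KK[z,t]$ as above.
\end{proof}

\begin{example}
Let $h\ge7$ be a prime, and let $X$ be the normalization of the hypersurface
$u^h=u_1u_2^2u_3^4$. Then $H$ consists of the triples $(a_1,a_2,a_3)$ of $h$-th roots of
unity with $a_1a_2^2a_3^4=1$. No ratio of two of the numbers $1,2,4$ equals $1$, $-1$ or
$-2$ modulo $h$. So $X$ is admissible.

Take $h=7$. The group $U_1$ contains $x_1\mapsto x_1+x_2^5x_3^3$. The semi-invariant
$t=x_1x_3^4+x_2^5$ is a vertex of $\cT_{x_3}$, but it is not a variable, since it has no
linear part. The Nagata-type automorphism
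$$
\exp\Bigl(x_3^3t^3\Bigl(x_3^4\frac{\partial}{\partial x_2}
-5x_2^4\frac{\partial}{\partial x_1}\Bigr)\Bigr)
$$
belongs to $U(x_3,t)$, and so to a conjugate of $W_3$. By Theorem~\ref{tfree}, it lies
outside the subgroup generated by the torus and the root subgroups.
\end{example}

\begin{remark} \label{rgor}
Corollary~\ref{cact} fails for every simplicial threefold $\AA^3/H$ such that some $H_i$
lies in $\mathrm{SL}_3$, including the case $H_i=1$. We adapt a construction of
Freudenburg~\cite{Fr2}. Write the coordinates as $x,y,z$ with $y=x_i$. Then $p=xz+y^a$
is semi-invariant for some $a\ge2$. The characters of $x$ and $p$ generate the
character group, so $p^my+x^n$ is semi-invariant for some $m\ge1$ and $n\ge2$. Put
$$
q=\bigl((p^my+x^n)^a-p^{am+1}\bigr)/x\in A .
$$
Over $\KK(p)$, the automorphism fixing $x$ and sending $y$ to $y+x^n/p^m$ takes $z$ to a
multiple of $q$. Conjugate $z\partial_y-ay^{a-1}\partial_x$ by it and clear
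denominators. We obtain a semi-invariant LND of $A$. Its kernel is $\KK[p,q]$, because
$q$ is non-constant modulo each $p-c$. Since $H$ acts faithfully on the kernel, the
product of this LND with a suitable monomial in $p,q$ commutes with $H$. The resulting
$\GG_a$-action preserves no coordinate, as $p$ and $q$ have no linear terms.
\end{remark}

\end{document}
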